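\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}

\newcommand{\B}[1]{\mathbb{#1}}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\ql}{\B{Q}_l}
\newcommand{\fq}{\B{F}_q}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\semi}{\mathrm{ss}}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\lambda}
\newcommand{\dt}{\delta}
\newcommand{\Dt}{\Delta}
\newcommand{\Gm}{\Gamma}

\begin{document}

\title[A Castelnuovo--Severi inequality]{A Castelnuovo--Severi inequality in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the eigenvalues of an effective correspondence on the $l$-adic cohomology of a smooth projective variety, in any characteristic, by the degrees of the correspondence. The constant is explicit and depends only on the dimension and the degree of the variety. We deduce Conjecture $G_r$ of Hu and Truong over finite fields, their norm comparison and dynamical degree comparison conjectures up to semisimplification, and an estimate for the intersection number with a graph of Frobenius which is linear in the correspondence.
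\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

Weil \cite{We} derived the Riemann hypothesis for curves from the inequality of Castelnuovo and Severi. That inequality applies to every correspondence $C$ on a curve, and it implies that the eigenvalues of $C$ on $H^1$ are at most $\sqrt{\deg(c_1)\deg(c_2)}$ in absolute value, where $c_1,c_2$ are the two projections. In this paper we prove a bound of this kind in all dimensions.

Over $\B{C}$ such bounds come from Hodge theory (see \cite{Se} and \cite[Prop 5.8]{Di}). In positive characteristic, Deligne's theorem \cite{De} treats the Frobenius. The works \cite{Hr}, \cite{Va}, \cite{SV} treat a power of Frobenius composed with a correspondence of bounded degree. Following \cite{ES} and \cite{Tr1}, Xie \cite{Xi} has treated surjective endomorphisms and, in a weaker form, finite correspondences. We make no assumption on the degree or on the projections. In particular, our result applies to all iterates of a rational map.

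Let $k$ be an algebraically closed field, and let $X\subset\B{P}^N_k$ be a smooth connected projective variety of dimension $d\geq 1$ and degree $\dt$. Let $h$ be the hyperplane class, and let $h_1,h_2$ be its pullbacks under the projections $p_1,p_2:X\times X\to X$. Fix a prime $l$ invertible in $k$ and an embedding $\iota:\ql\hookrightarrow\B{C}$. Set $H^i(X):=H^i(X,\ql)\otimes_{\iota}\B{C}$ and $b_i:=\dim H^i(X)$.

A {\em correspondence} will be a $\B{Q}$-linear combination $Z$ of $d$-dimensional subvarieties of $X\times X$. It is {\em effective} if the coefficients are non-negative. It acts on $H^i(X)$ by the rule $H^i(Z)(x):=(p_2)_*([Z]\cup p_1^*x)$. For effective $Z$ we set
\[
\deg_j(Z):=[Z]\cdot h_1^jh_2^{d-j},\qquad
D_i(Z):=\sqrt{\deg_{\lfloor i/2\rfloor}(Z)\deg_{\lceil i/2\rceil}(Z)},
\]
where $0\leq j\leq d$ and $0\leq i\leq 2d$.

The operators $H^i(Z)$ span a subalgebra $R^i\subset\End H^i(X)$. Let $H^i(X)^{\semi}$ be the direct sum of the Jordan--H\"older factors of the $R^i$-module $H^i(X)$. Passing to $H^i(X)^{\semi}$ does not change traces or eigenvalues. Throughout the paper,
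\[
A:=(8\dt)^d.
\]

\begin{Thm} \label{T:main}
For every $i$ there is a norm on $H^i(X)^{\semi}$ such that, for every effective correspondence $Z$, the operator norm of $H^i(Z)$ on $H^i(X)^{\semi}$ satisfies
\[
\|H^i(Z)\|\leq A\,D_i(Z).
\]
In particular, every eigenvalue $\la$ of $H^i(Z)$ on $H^i(X)$ satisfies $|\la|\leq A\,D_i(Z)$.
\end{Thm}

The powers of Frobenius show that the order of magnitude $D_i(Z)$ cannot be improved. The constant has to grow with $\dt$: if $L$ is a line on a smooth surface of degree $\dt$ in $\B{P}^3$, then $Z=L\times L$ has $D_2(Z)=1$ and has the eigenvalue $2-\dt$.

Below, $\|\cdot\|$ always denotes the operator norm from Theorem \ref{T:main}.

Our first application is Conjecture $G_r$ of Hu and Truong \cite{HT1}, which has two parts. The first says that for $r\in\B{Q}_{>0}$ the operator acting on each $H^i(X)$ by $r^i$ comes from a correspondence $G_r$. This is equivalent to the K\"unneth standard conjecture for $X$. The second says that
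\begin{equation} \label{Eq:gr}
|G_r\circ Z|_{\rm num}\leq c\sum_{j=0}^d\binom{d}{j}r^{2j}\deg_j(Z)
\end{equation}
for effective $Z$ whose components dominate both factors. Here $|\cdot|_{\rm num}$ is a norm on real correspondences modulo numerical equivalence, and $c$ is independent of $r$ and $Z$.

The conjecture is proved in \cite{HT1} for abelian varieties and Kummer surfaces. For polarized endomorphisms it is deduced from the standard conjectures in \cite{HT2}. Whether the standard conjectures imply it in general is left open in \cite{HT1}.

\begin{Cor} \label{C:gr}
If $X$ satisfies the K\"unneth standard conjecture, then \eqref{Eq:gr} holds for all effective $Z$. In particular, Conjecture $G_r$ holds for every smooth projective variety over $\overline{\B{F}}_p$.
\end{Cor}

\begin{proof}[Proof of Corollary \ref{C:gr}]
Correspondences modulo numerical equivalence form a finite-dimensional space. So it is enough to bound $|[G_r\circ Z]\cdot[W]|$ for a fixed correspondence $W$. By the Lefschetz formula, this intersection number equals $\sum_i(-1)^ir^i\Tr(H^i({}^tW)H^i(Z))$. By Theorem \ref{T:main}, the $i$-th term is at most $b_iA\|H^i({}^tW)\|\,r^iD_i(Z)$ in absolute value. Since $r^iD_i(Z)\leq\sum_jr^{2j}\deg_j(Z)$, we get \eqref{Eq:gr}. Over $\overline{\B{F}}_p$ the K\"unneth conjecture is a theorem of Katz and Messing \cite{KM}.
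\end{proof}

Next, let $f$ be a dominant rational self-map of $X$ or, more generally, a dynamical correspondence in the sense of \cite{HT1}. The pullback $(f^n)^*$ by the $n$-th iterate equals $H^i(Z_n)$ for an effective correspondence $Z_n$. For a map, $Z_n$ is the transpose of the closure of the graph of $f^n$. The limits
\[
\la_j(f):=\lim_{n\to\infty}\deg_j(Z_n)^{1/n}
\]
exist (see \cite{Tr2}) and are called the dynamical degrees of $f$.

Truong conjectured that $\la_j(f)$ is also the growth rate of the norm of $(f^n)^*$ on $H^{2j}(X)$ (see \cite{Tr1} and \cite[Conj 1.3]{HT1}). The stronger norm comparison conjecture \cite[Conj 1.6]{HT1} amounts to a bound for the norm of $H^i(Z)$ on $H^i(X)$ by a constant multiple of $D_i(Z)$. Both conjectures hold for $H^i(X)^{\semi}$.

\begin{Cor} \label{C:ddc}
(a) There is $c>0$ such that every effective $Z$ satisfies
\[
c\deg_j(Z)\leq\|H^{2j}(Z)\|\leq A\deg_j(Z).
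\]

(b) For every $f$ as above we have
\[
\lim_{n\to\infty}\|H^{2j}(Z_n)\|^{1/n}=\la_j(f),\quad
\limsup_{n\to\infty}\|H^{2j+1}(Z_n)\|^{1/n}\leq\sqrt{\la_j(f)\la_{j+1}(f)}.
\]

(c) If homological and numerical equivalence agree for $d$-cycles on $X\times X$, then $H^i(X)^{\semi}\cong H^i(X)$. Hence both conjectures hold for $X$ in their original form.
\end{Cor}

\begin{proof}[Proof of Corollary \ref{C:ddc}]
(a) Let $W$ be a correspondence of class $h_1^{d-j}h_2^j$. Then $H^{2j}(W)$ sends $x$ to $(x\cdot h^{d-j})h^j$. Therefore
\[
\deg_j(Z)=\Tr(H^{2j}(W)H^{2j}(Z))\leq b_{2j}\|H^{2j}(W)\|\,\|H^{2j}(Z)\|.
\]
The upper bound is Theorem \ref{T:main}.

(b) Apply (a) and Theorem \ref{T:main} to $Z_n$.

(c) Correspondences modulo numerical equivalence form a finite-dimensional semisimple $\B{Q}$-algebra \cite{Ja}. Under our assumption, $R^i$ is a quotient of its complexification. So $H^i(X)$ is a semisimple $R^i$-module.
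\end{proof}

We do not prove these two conjectures for $H^i(X)$ itself in general. In the case of norm comparison, such a proof would also give the semisimplicity of Frobenius (see \cite[Thm 1.11]{HT1}). The remaining corollaries involve no semisimplification. Denote by $\rho_i(Z)$ the spectral radius of $H^i(Z)$.

\begin{Cor} \label{C:stable}
Let $Z_1,Z_2,\ldots$ be effective correspondences such that $H^i(Z_n)=H^i(Z_1)^n$ for all $i$ and $n$. Then
\[
\rho_{2j}(Z_1)=\lim_{n\to\infty}\deg_j(Z_n)^{1/n},\qquad
\rho_{2j+1}(Z_1)\leq\sqrt{\rho_{2j}(Z_1)\rho_{2j+2}(Z_1)}.
\]
\end{Cor}

\begin{proof}[Proof of Corollary \ref{C:stable}]
We have $\rho_i(Z_1)=\lim_n\|H^i(Z_n)\|^{1/n}$ by Gelfand's formula. Now use Corollary \ref{C:ddc}(a) for even $i$, and Theorem \ref{T:main} for odd $i$.
\end{proof}

This proves Truong's conjecture for every $f$ such that $(f^n)^*=(f^*)^n$ on cohomology. It also applies to the powers of an effective correspondence which is finite over one of the factors. For such correspondences it was shown in \cite{Xi} that the cohomological and the numerical spectral radii have the same logarithmic concave envelope. Corollary \ref{C:stable} gives the equality in each even degree.

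For an arbitrary dominant rational map $f$, pullback is functorial on the image $H^i_{\rm gen}(X)$ of $H^i(X)$ in $\varinjlim_UH^i(U)$, where $U$ runs over the non-empty open subsets of $X$.

\begin{Cor} \label{C:gen}
Every eigenvalue $\la$ of $f^*$ on $H^i_{\rm gen}(X)$ satisfies $|\la|^2\leq\la_{\lfloor i/2\rfloor}(f)\la_{\lceil i/2\rceil}(f)$.
\end{Cor}

\begin{proof}[Proof of Corollary \ref{C:gen}]
On an open set where $f^n$ is a morphism, $H^i(Z_n)$ is the usual pullback. So $H^i(Z_n)$ induces the $n$-th power of $f^*$ on the quotient $H^i_{\rm gen}(X)$. Thus $\la^n$ is an eigenvalue of $H^i(Z_n)$, and $|\la|^n\leq A\,D_i(Z_n)$ for all $n$.
\end{proof}

Finally, we return to the intersection problem of \cite{Hr} and \cite{Va}. Assume that $k$ has characteristic $p>0$, and let $q$ be a power of $p$. Let $\Gm_q\subset X\times X^{(q)}$ be the graph of the relative Frobenius $F:X\to X^{(q)}$. The numbers $\deg_j$ and $D_i$ are defined for cycles on $X\times X^{(q)}$ in the same way as above.

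\begin{Cor} \label{C:lw}
Let $C\subset X\times X^{(q)}$ be a subvariety of dimension $d$, and let $c_1:C\to X$ be the first projection. Then
\[
\big|[C]\cdot[\Gm_q]-\deg(c_1)q^d\big|\leq A\sum_{i=0}^{2d-1}b_iD_i(C)q^{i/2}.
\]
\end{Cor}

\begin{proof}[Proof of Corollary \ref{C:lw}]
The flat pullback $Z:=(\Id\times F)^*[C]$ is an effective correspondence, and $\deg_j(Z)=q^j\deg_j(C)$. By the projection formula and the Lefschetz formula, $[C]\cdot[\Gm_q]=\sum_i(-1)^i\Tr H^i(Z)$. The term with $i=2d$ equals $\deg_d(Z)/\dt=\deg(c_1)q^d$. The other terms are bounded by Theorem \ref{T:main}.
\end{proof}

This estimate concerns intersection numbers on a projective variety, whereas \cite{Hr} and \cite{SV} count points on open varieties. On the other hand, it holds for all $q$ and all $C$, and it grows only linearly with the degrees of $C$.

Here is an outline of the proof of Theorem \ref{T:main}. It suffices to show that for all $d$-dimensional subvarieties $C_1,\ldots,C_m$ of $X\times X$ we have
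\begin{equation} \label{Eq:word}
|\Tr(H^i(C_m)\cdots H^i(C_1))|\leq b_iA^m\prod_{a=1}^mD_i(C_a).
\end{equation}

A composition of effective correspondences need not be effective. Our main step shows that its Lefschetz number is nevertheless at most $A^m\sum_j\prod_a\deg_j(C_a)$. It is important that degrees with different indices $j$ are never multiplied together.

We then specialize to a finite field. We apply this bound to a high power of $C_m\circ\cdots\circ C_1$, composed with a positive or a negative power of Frobenius. By purity, this has the same effect as rescaling $H^i(X)$ by $r^{i/2}$ and the $j$-th degree by $r^j$, for an arbitrary real $r>0$. The degrees of a subvariety are log-concave, so a suitable choice of $r$ yields \eqref{Eq:word}.

In Section 1 we collect the properties of degrees which we need. Section 2 contains the bound for Lefschetz numbers. In Section 3 we twist by Frobenius, and in Section 4 we prove the theorem.

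The idea of combining powers of a correspondence with arbitrary powers of Frobenius is due to Xie \cite{Xi}, who uses it for correspondences whose powers remain effective. Submultiplicative bounds for compositions of cycles appear in \cite{Hr}, \cite[App B]{SV} and \cite{Tr2}. The use of log-concavity to choose $r$ is taken from \cite{HT1}. The cycles $v_a$ in Section 2 are those of the St\"uckrad--Vogel algorithm (see \cite{vG}). The only deep result used in the proof of Theorem \ref{T:main} is Deligne's theorem.

\section{Degrees of correspondences}

From now on, all cycles and Chow groups have rational coefficients.

\begin{Emp} \label{E:lef}
{\bf Lefschetz numbers.} (a) For correspondences $Z_1,\ldots,Z_m$ we set
\[
L(Z_1,\ldots,Z_m):=\sum_{i=0}^{2d}(-1)^i\Tr(H^i(Z_m)\cdots H^i(Z_1)).
\]

(b) Write points of $X^{2m}$ as $(x_1,y_1,\ldots,x_m,y_m)$, and set $x_{m+1}:=x_1$. Then $L(Z_1,\ldots,Z_m)$ is the intersection number of $Z_1\times\cdots\times Z_m$ with the subvariety given by the equations $y_a=x_{a+1}$, $a=1,\ldots,m$. This follows from the definition of the composition of correspondences \cite[16.1]{Fu} and the Lefschetz formula \cite[1.3]{Kl}.
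\end{Emp}

\begin{Emp} \label{E:super}
{\bf Remark.} Let $Z=\sum_en_eC_e$ be effective. The functions $\deg_j$ are linear and are non-negative on effective cycles. So the Cauchy--Schwarz inequality gives $\sum_en_eD_i(C_e)\leq D_i(Z)$.
\end{Emp}

\begin{Lem} \label{L:concave}
Let $C_1,\ldots,C_m\subset X\times X$ be subvarieties of dimension $d$, and set $w_j:=\prod_a\deg_j(C_a)$. Then for every $0\leq i\leq 2d$ we have
\[
\inf_{r>0}\ \max_{0\leq j\leq d}\ w_jr^{j-i/2}\leq\prod_{a=1}^mD_i(C_a).
\]
\end{Lem}

\begin{proof}
For a rational $\epsilon>0$, set
\[
u_j:=\prod_{a=1}^m\big([C_a]\cdot(h_1+\epsilon h_2)^j(\epsilon h_1+h_2)^{d-j}\big).
\]
Then $u_j\geq w_j$, and $u_j\to w_j$ as $\epsilon\to 0$. So it is enough to find $r>0$ such that
\begin{equation} \label{Eq:u}
\max_ju_jr^{j-i/2}=\sqrt{u_{\lfloor i/2\rfloor}u_{\lceil i/2\rceil}}.
\end{equation}

The classes $h_1+\epsilon h_2$ and $\epsilon h_1+h_2$ are ample, so $u_j>0$. Each $C_a$ is irreducible, so the Khovanskii--Teissier inequalities give $u_j^2\geq u_{j-1}u_{j+1}$. (They hold in every characteristic; see \cite[1.6.A]{La}.) Thus the ratios $u_{j+1}/u_j$ do not increase with $j$.

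Consequently, for $0\leq e<d$ and $r:=u_e/u_{e+1}$, the sequence $u_jr^j$ attains its maximum both at $j=e$ and at $j=e+1$. This $r$ satisfies \eqref{Eq:u} for $i=2e$, $2e+1$ and $2e+2$.
\end{proof}

\section{Main technical result}

\begin{Emp} \label{E:pos}
{\bf Positivity.} Let $S$ be a projective scheme over $k$, and let $v$ be an effective cycle on $S$.

(a) We call a product of $n$ nef divisor classes on $S$ a {\em nef monomial of degree $n$}. If $v$ has dimension $n$, then $\gamma\cdot v\geq 0$ for every such monomial $\gamma$.

(b) Let $\C{E}$ be a globally generated vector bundle on $S$. The cap product of $v$ with a Schur polynomial in the Chern classes of $\C{E}$ is represented by an effective cycle (see \cite[Ex 12.1.7]{Fu}). The polynomial $c_e$ is a Schur polynomial, and $c_1^e-c_e$ is a non-negative combination of Schur polynomials. Hence both $c_e(\C{E})\cap v$ and $(c_1(\C{E})^e-c_e(\C{E}))\cap v$ are represented by effective cycles.
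\end{Emp}

The next lemma is due to Mumford (see \cite{BM}). We recall the argument, which works in every characteristic.

\begin{Lem} \label{L:double}
The divisor class $(\dt-d-2)h-K_X$ is base point free.
\end{Lem}

\begin{proof}
If $N\leq d+1$, then the class is zero, so assume that $N\geq d+2$. Fix a closed point $x\in X$. Let $J$ be the closure of the union of the lines joining $x$ to the other points of $X$, together with the embedded tangent space at $x$. Then $\dim J\leq d+1$, so there is a linear subspace of dimension $N-d-2$ disjoint from $J$.

Projection from this subspace defines a finite morphism $\pi$ from $X$ onto a hypersurface $X'\subset\B{P}^{d+1}$. It is unramified at $x$, and $\pi^{-1}(\pi(x))=\{x\}$. Hence $\pi$ is an isomorphism over a neighborhood of $\pi(x)$, and $X'$ has degree $\dt$. By duality, $\pi_*\omega_X=\C{H}om(\pi_*\C{O}_X,\omega_{X'})$. Evaluation at $1$ therefore gives a morphism $\omega_X\to\pi^*\omega_{X'}=\C{O}_X(\dt-d-2)$, which is an isomorphism at $x$.
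\end{proof}

\begin{Lem} \label{L:chern}
Let $S$ be a projective scheme with a morphism to $X$, and let $v$ be an effective cycle on $S$ of dimension $n+b$, where $0\leq b\leq d$. Then there are effective $n$-cycles $v^+,v^-$ on $S$ such that $c_b(T_X)\cap v=v^+-v^-$ in the Chow group, and
\[
\gamma\cdot(v^++v^-)\leq\binom{d+1}{b}\dt^b\,(\gamma h^b\cdot v)
\]
for every nef monomial $\gamma$ of degree $n$.
\end{Lem}

\begin{proof}
Let $\C{P}$ be the bundle of first order principal parts of $\C{O}_X(1)$. It is an extension of $\C{O}_X(1)$ by $\Omega_X(1)$, and it is globally generated because $\C{O}_X(1)$ is very ample. We have $c(\Omega_X)=c(\C{P}(-1))$, hence
\begin{equation} \label{Eq:chern}
c_b(T_X)=\sum_{e=0}^b(-1)^e\binom{d+1-e}{b-e}h^{b-e}c_e(\C{P}).
\end{equation}
By \ref{E:pos}(b), each $h^{b-e}c_e(\C{P})\cap v$ is represented by an effective cycle. Let $v^+$ and $v^-$ collect the terms of \eqref{Eq:chern} with even and odd $e$, respectively.

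We have $c_1(\C{P})=K_X+(d+1)h$. So both $c_1(\C{P})$ and $(\dt-1)h-c_1(\C{P})$ are nef, the latter by Lemma \ref{L:double}. Using \ref{E:pos}, we get
\[
\gamma h^{b-e}c_e(\C{P})\cdot v\leq\gamma h^{b-e}c_1(\C{P})^e\cdot v\leq(\dt-1)^e(\gamma h^b\cdot v).
\]
It remains to note that
\[
\sum_{e=0}^b\binom{d+1-e}{b-e}(\dt-1)^e\leq\binom{d+1}{b}\sum_{e=0}^b\binom{b}{e}(\dt-1)^e=\binom{d+1}{b}\dt^b.\qedhere
\]
\end{proof}

\begin{Emp} \label{E:setup}
{\bf Set up.} Let $\Dt\subset X\times X$ be the diagonal, and set $M:=h_1+h_2$. We identify $\Dt$ with $X$. Its normal bundle is then $T_X$, and $M|_{\Dt}=2h$. As a scheme, $\Dt$ is cut out by the $2\times2$ minors of the matrix formed by the two sets of homogeneous coordinates. These minors are sections of $\C{O}(M)$.

Let $Y$ be a smooth projective variety, and let $p_Y:X\times X\times Y\to Y$ be the projection.
\end{Emp}

\begin{Prop} \label{P:diag}
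In the situation of \ref{E:setup}, let $V$ be an effective cycle of dimension $n+d$ on $X\times X\times Y$. Then there are effective $n$-cycles $V^+,V^-$ on $Y$ such that

(i) $(p_Y)_*([\Dt\times Y]\cdot V)=V^+-V^-$ in the Chow group of $Y$;

(ii) $\gamma\cdot(V^++V^-)\leq(4\dt)^d(\gamma M^d\cdot V)$ for every nef monomial $\gamma$ of degree $n$ on $Y$.
\end{Prop}

\begin{proof}
By linearity, we may assume that $V$ is a subvariety. Let $S$ be the schematic intersection of $V$ with $\Dt\times Y$. By \cite[Prop 6.1(a)]{Fu}, the class $[\Dt\times Y]\cdot V$ is the image of the $n$-dimensional part $\alpha$ of $c(T_X)\cap s(S,V)$. We will write $\alpha$ as a difference of two effective cycles on $S$, and take their images in $Y$ as $V^{\pm}$.

Assume first that $S=V$. Then $\alpha=c_d(T_X)\cap[V]$ and $M=2h$ on $V$. So Lemma \ref{L:chern} gives (ii) with the constant $(d+1)2^{-d}\dt^d\leq(4\dt)^d$.

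Now assume that $S\neq V$. Let $\wt{V}$ be the blow-up of $V$ along $S$. Let $E\subset\wt{V}$ be the exceptional divisor, and $\eta:E\to S$ the projection. By \cite[Cor 4.2.2]{Fu},
\[
\alpha=\sum_{b=0}^{d-1}c_b(T_X)\cap\eta_*\big((-E)^{d-1-b}\cap[E]\big).
\]
Since $S$ is cut out by sections of $\C{O}(M)$, the class $\xi:=M-E$ on $\wt{V}$ is base point free. Therefore, for $0\leq a\leq d-1$, the class $\eta_*(\xi^a\cap[E])$ is represented by an effective cycle $v_a$ on $S$, of dimension $n+d-1-a$. On $E$ we have $-E=\xi-2h$. Hence
\begin{equation} \label{Eq:alpha}
\alpha=\sum_{a+b\leq d-1}\binom{d-1-b}{a}c_b(T_X)\cap\big((-2h)^{d-1-a-b}\cap v_a\big).
\end{equation}

Represent each $(2h)^{d-1-a-b}\cap v_a$ by an effective cycle, apply Lemma \ref{L:chern} to it, and collect the terms of \eqref{Eq:alpha} according to their signs. This defines $V^+$ and $V^-$, which satisfy (i).

To check (ii), set $t_a:=\gamma M^{d-1-a}\cdot v_a\geq0$. Since $M=2h$ on $S$, we get
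\[
\gamma\cdot(V^++V^-)\leq\sum_{a+b\leq d-1}\binom{d-1-b}{a}\binom{d+1}{b}\Big(\frac{\dt}{2}\Big)^bt_a
\leq4^d\dt^{d-1}\sum_{a=0}^{d-1}t_a.
\]
Here we used that $\binom{d-1-b}{a}\leq2^{d-1}$ and $\sum_b\binom{d+1}{b}\leq2^{d+1}$. Finally, since $E=M-\xi$ and $\xi$ is nef, we have
\[
\sum_{a=0}^{d-1}t_a=\sum_{a=0}^{d-1}\gamma M^{d-1-a}\xi^a(M-\xi)\cdot[\wt{V}]
=\gamma(M^d-\xi^d)\cdot[\wt{V}]\leq\gamma M^d\cdot[V].\qedhere
\]
\end{proof}

\begin{Cor} \label{C:lef}
For all effective correspondences $Z_1,\ldots,Z_m$ we have
\[
|L(Z_1,\ldots,Z_m)|\leq A^m\sum_{j=0}^d\prod_{a=1}^m\deg_j(Z_a).
\]
\end{Cor}

\begin{proof}
Let $M_a$ be the pullback of $M$ from the $a$-th factor of $(X\times X)^m$. We claim that every effective cycle $V$ of dimension $md$ on $(X\times X)^m$ satisfies
\begin{equation} \label{Eq:ind}
|[\Dt^m]\cdot V|\leq(4\dt)^{dm}(M_1^d\cdots M_m^d\cdot V).
\end{equation}
This is clear for $m=0$. For $m>0$, apply Proposition \ref{P:diag} with $Y=(X\times X)^{m-1}$. By (i), we have $[\Dt^m]\cdot V=[\Dt^{m-1}]\cdot(V^+-V^-)$. Now \eqref{Eq:ind} follows from the induction hypothesis for $V^{\pm}$ and from (ii) with $\gamma=M_2^d\cdots M_m^d$.

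In the notation of \ref{E:lef}(b), identify $X^{2m}$ with $(X\times X)^m$ so that the $a$-th factor has coordinates $(y_a,x_{a+1})$. Take $V:=Z_1\times\cdots\times Z_m$. Then the left hand side of \eqref{Eq:ind} is $|L(Z_1,\ldots,Z_m)|$.

To compute the right hand side, expand
\[
M_a^d=\sum_{j_a=0}^d\binom{d}{j_a}h(y_a)^{d-j_a}h(x_{a+1})^{j_a},
\]
where $h(z)$ denotes the pullback of $h$ by the coordinate $z$. In the term indexed by $(j_1,\ldots,j_m)$, the $d$-dimensional cycle $Z_a$ is paired with $h(x_a)^{j_{a-1}}h(y_a)^{d-j_a}$, where $j_0:=j_m$. So this term vanishes unless all the $j_a$ are equal. Thus
\[
M_1^d\cdots M_m^d\cdot V=\sum_{j=0}^d\binom{d}{j}^m\prod_{a=1}^m\deg_j(Z_a).
\]
Since $\binom{d}{j}\leq2^d$, the assertion follows.
\end{proof}

\section{Twisting by Frobenius}

\begin{Emp} \label{E:frob}
{\bf Powers of Frobenius.} Assume that $k=\overline{\B{F}}_q$ and that $X\subset\B{P}^N$ is defined over $\fq$. Let $F:X\to X$ be the geometric Frobenius over $\fq$, and let $\phi:=F^*$ be its action on cohomology.

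(a) For $n\geq0$, let $\Phi_n$ be the transpose of the graph of $F^n$. For $n<0$, let $\Phi_n$ be $q^{nd}$ times the graph of $F^{-n}$. We have $F^*h=qh$ and $F_*F^*=q^d$. Hence, for every $n\in\B{Z}$, the correspondence $\Phi_n$ is effective, $H^i(\Phi_n)=\phi^n$, and $\deg_j(\Phi_n)=\dt q^{nj}$.

(b) If a correspondence $Z$ is defined over $\fq$, then $H^i(Z)$ commutes with $\phi$.

(c) By Deligne's theorem \cite{De}, the eigenvalues of $\phi$ on $H^i(X)$ have absolute value $q^{i/2}$. So the characteristic polynomials of $\phi$ in different degrees are coprime. Hence there is a polynomial $P_i\in\B{C}[t]$ such that $P_i(\phi)$ is the identity on $H^i(X)$ and is zero in all other degrees.
\end{Emp}

For an endomorphism $U$ of a finite-dimensional complex vector space, we denote its spectral radius by $\rho(U)$. Recall that $\rho(U)=\limsup_{u\to\infty}|\Tr(U^u)|^{1/u}$.

\begin{Prop} \label{P:twist}
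In the situation of \ref{E:frob}, let $Z_1,\ldots,Z_m$ be effective correspondences defined over $\fq$. Set $T_i:=H^i(Z_m)\cdots H^i(Z_1)$ and $w_j:=\prod_a\deg_j(Z_a)$. Then for every real $r>0$ we have
\[
\rho(T_i)\leq A^m\max_{0\leq j\leq d}w_jr^{j-i/2}.
\]
\end{Prop}

\begin{proof}
By continuity, we may assume that $r=q^{n/s}$, where $n\in\B{Z}$ and $s\geq1$ is an integer. Set
\[
U_e:=T_e^s\phi^n\in\End H^e(X),\qquad B:=A^{ms}\max_jw_j^sq^{nj}.
\]

Let $u\geq1$ and $b\geq0$ be integers. By \ref{E:frob}(a),(b), the sum $\sum_e(-1)^e\Tr(U_e^u\phi^b)$ is the Lefschetz number of the sequence consisting of $su$ copies of $(Z_1,\ldots,Z_m)$ followed by $\Phi_{nu+b}$. Therefore Corollary \ref{C:lef} gives
\[
\Big|\sum_e(-1)^e\Tr(U_e^u\phi^b)\Big|\leq A^{msu+1}\sum_{j=0}^dw_j^{su}\dt q^{(nu+b)j}\leq(d+1)A\dt q^{bd}B^u.
\]
Take the linear combination of these sums whose coefficients are those of the polynomial $P_i$ from \ref{E:frob}(c). We get $|\Tr(U_i^u)|\leq cB^u$, where $c$ is independent of $u$. Hence $\rho(U_i)\leq B$.

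The operators $T_i$ and $\phi$ commute, so they can be triangularized simultaneously. All eigenvalues of $\phi$ on $H^i(X)$ have absolute value $q^{i/2}$, thus $\rho(U_i)=\rho(T_i)^sq^{ni/2}$. Taking $s$-th roots in the inequality $\rho(U_i)\leq B$, we get the assertion.
\end{proof}

The size of the finite field does not appear in Proposition \ref{P:twist}. This is why the constant in Theorem \ref{T:main} depends only on $d$ and $\dt$.

\section{Proof of the main theorem}

The field $k$ is again an arbitrary algebraically closed field.

\begin{Prop} \label{P:trace}
For all effective correspondences $Z_1,\ldots,Z_m$ we have
\[
|\Tr(H^i(Z_m)\cdots H^i(Z_1))|\leq b_iA^m\prod_{a=1}^mD_i(Z_a).
\]
\end{Prop}

\begin{proof}
The proof has three steps.

{\bf Step 1.} The trace is linear in each $Z_a$. So, by Remark \ref{E:super}, we may assume that each $Z_a$ is a subvariety $C_a$. Set $T:=H^i(C_m)\cdots H^i(C_1)$ and $w_j:=\prod_a\deg_j(C_a)$.

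{\bf Step 2.} We claim that $\rho(T)\leq A^m\max_jw_jr^{j-i/2}$ for every $r>0$.

There is a finitely generated subring $\Lambda\subset k$ containing $1/l$ over which our data have models with the following properties. The model $\C{X}\subset\B{P}^N_{\Lambda}$ of $X$ is smooth and projective, with geometrically connected fibers. The models $\C{C}_a\subset\C{X}\times_{\Lambda}\C{X}$ of the $C_a$ are closed subschemes, flat over $\Lambda$.

Choose a closed point of $\operatorname{Spec}\Lambda$. Its residue field is a finite field $\fq$. Let $X_0$ be the geometric fiber of $\C{X}$ at this point, and let $Z_{a,0}$ be the cycle of the corresponding fiber of $\C{C}_a$. Then $X_0$ has dimension $d$ and degree $\dt$. The correspondences $Z_{a,0}$ are effective and are defined over $\fq$.

Smooth and proper base change gives an isomorphism $H^*(X)\cong H^*(X_0)$. It is compatible with cup products and trace maps, and the induced isomorphism for $X\times X$ sends the class of $C_a$ to the class of $Z_{a,0}$ (compare \cite[20.3]{Fu}). So it identifies $H^i(C_a)$ with $H^i(Z_{a,0})$, and $\deg_j(C_a)=\deg_j(Z_{a,0})$. The claim now follows from Proposition \ref{P:twist}.

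{\bf Step 3.} Take the infimum over $r$ in Step 2, and apply Lemma \ref{L:concave} to the subvarieties $C_a$. We get $\rho(T)\leq A^m\prod_aD_i(C_a)$. Since $|\Tr(T)|\leq b_i\rho(T)$, the proposition follows.
\end{proof}

\begin{Emp} \label{E:rad}
{\bf The trace form.} Let $I\subset R^i$ be the set of all $x$ such that $\Tr(yx)=0$ for every $y\in R^i$. This is a two-sided ideal. Its elements are nilpotent, since all their powers have trace zero. It contains the radical of $R^i$, since elements of the radical are nilpotent. Thus $I$ is the radical of $R^i$, and so it acts by zero on $H^i(X)^{\semi}$.
\end{Emp}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\C{S}\subset R^i$ be the multiplicative monoid generated by the operators $H^i(Z)$, where $Z$ is effective and $A\,D_i(Z)\leq1$. By Proposition \ref{P:trace}, we have $|\Tr(x)|\leq b_i$ for every $x\in\C{S}$.

For every subvariety $C$ of dimension $d$, some positive multiple of $H^i(C)$ lies in $\C{S}$. Hence we can choose $y_1,\ldots,y_t\in\C{S}$ which span $R^i$. By \ref{E:rad}, the function $x\mapsto\max_e|\Tr(y_ex)|$ is a norm on $R^i/I$. It is at most $b_i$ on $\C{S}$, because $y_ex\in\C{S}$ for $x\in\C{S}$. Therefore the image of $\C{S}$ in $\End H^i(X)^{\semi}$ is bounded.

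Choose any norm $|\cdot|$ on $H^i(X)^{\semi}$, and set
\[
\|v\|:=\sup_{x\in\C{S}}|xv|.
\]
This is a norm, because $\C{S}$ contains the identity and has bounded image. Every element of $\C{S}$ has operator norm at most $1$ with respect to it.

Now let $Z$ be effective. For every rational number $c>A\,D_i(Z)$ we have $H^i(Z/c)\in\C{S}$, thus $\|H^i(Z)\|\leq c$. Hence $\|H^i(Z)\|\leq A\,D_i(Z)$. Finally, $H^i(Z)$ has the same eigenvalues on $H^i(X)$ and on $H^i(X)^{\semi}$, and their absolute values do not exceed the operator norm.
\end{proof}

\end{document}
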